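\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\bk}{\backslash}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}

\title{Shrinking targets beyond the spectral bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal lower bound for the critical exponent in the shrinking target problem, valid for all ergodic actions of a simple Lie group of higher rank. For the volume norm it matches the upper bound, so temperedness is not needed. We also improve the spectral bound of Ghosh and Kelmer in rank one, and give applications to logarithm laws and to lifting in finite quotients of lattices.
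\end{abstract}

\maketitle

\section{Introduction}
Let $H$ be a connected semisimple Lie group with finite center and no compact factors, acting ergodically on the right on a standard probability space $(X,\mu)$ and preserving $\mu$. How large must a ball in $H$ be for a typical orbit to reach a given small set? Ghosh and Kelmer \cite{GK} bounded its size in terms of the spectral gap, and their bound is the one predicted by volume when the action is tempered. We show that in higher rank there is a second mechanism, which does not depend on the size of the gap. It comes from the rigidity of stationary measures, and for a natural choice of balls it gives the predicted answer for \emph{every} action.

\subsection{The shrinking target problem}
Fix a Cartan decomposition $H=K\exp(\fa^+)K$, with Cartan projection $a:H\to\fa^+$, and let $\rho$ be half the sum of the positive roots, counted with multiplicity. By a \emph{norm} on $H$ we mean a positive Borel function satisfying
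\[
\log\|h^{-1}\|=p(a(h))+O(1),
\]
where $p:\fa\to\R$ is convex, Weyl invariant, positively homogeneous, and positive away from $0$. Examples are the matrix norms in any representation with finite kernel, the exponential of the Riemannian distance on $H/K$, and the \emph{volume norm}
\[
\|h\|=e^{\ell(h)},\qquad \ell(h)=2\rho(a(h)).
\]
Let $H_T=\{h:\|h\|\le T\}$, let $m$ be Haar measure, and set
\[
d_H=\max_{Y\in\fa^+\setminus0}\frac{2\rho(Y)}{p(Y)},\qquad
d_{\min}=\min_{Y\in\fa^+\setminus0}\frac{2\rho(Y)}{p(Y)}.
\]
Then $m(H_T)=T^{d_H+o(1)}$. For the volume norm $d_{\min}=d_H=1$.

A family of \emph{shrinking targets} is a decreasing family of Borel sets $\{A_t\}_{t\ge1}$ with $\mu(A_t)\asymp1/t$. It is \emph{stable} if $\mu(A_tU)\asymp 1/t$ for a compact neighborhood $U$ of the identity. As in \cite{GK}, let $\alpha(x)\in[0,\infty]$ be the infimum of those $\eta\geq 0$ for which $\{h:xh\in A_{\|h\|^\eta}\}$ is bounded. The \emph{critical exponent} $\alpha_{H,A}$ is its almost sure value. For stable targets $\alpha_{H,A}\le d_H$ by \cite{GK}. Our first result is a lower bound with no spectral hypothesis.

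\begin{thm}\label{t:univ}
Let $H$ be simple of real rank at least two, with any norm. For every ergodic action and every family of shrinking targets,
\[
\alpha_{H,A}\ge d_{\min}.
\]
Equality holds for some ergodic action and some stable family.
\end{thm}

We can also say exactly when the exponent is independent of the action and the targets.

\begin{cor}\label{c:char}
Let $H$ be simple. Then $\alpha_{H,A}=d_H$ for all ergodic actions and all stable targets if and only if $H$ has real rank at least two and $p$ is proportional to $\rho$ on $\fa^+$, that is, the norm is comparable to a power of the volume norm.
\end{cor}

\subsection{Mean ergodic theorem}
Let $\pi_Tf(x)=m(H_T)^{-1}\int_{H_T}f(xh)\,dm(h)$. The action satisfies an effective mean ergodic theorem with exponent $\kappa\in(0,\frac12]$ if
\begin{equation}\label{e:met}
\Big\|\pi_Tf-\int f\,d\mu\Big\|_2\le C_0\,m(H_T)^{-\kappa}\|f\|_2
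\end{equation}
for all $f\in L^2(X)$ and all $T$ with $m(H_T)\geq1$. The main theorem of \cite{GK} is that \eqref{e:met} implies
\begin{equation}\label{e:GK}
\alpha_{H,A}\ge2\kappa d_H.
\end{equation}
The same $L^2$ mechanism underlies \cite{GGN,KY,GKY}. For certain targets in arithmetic quotients, density theorems give optimal exponents in the absence of temperedness \cite{JK,AJ}. We know of no earlier improvement of \eqref{e:GK} for general actions and targets.

Let $\gamma_i$, $i\in\Delta=\{1,\dots,r\}$, be the simple restricted roots. For $I\subseteq\Delta$, let $I^\circ$ be obtained by deleting the isolated vertices from the Dynkin diagram of $I$. Let $\psi_I$ be the dominant Weyl conjugate of half the sum of the positive roots in the span of $\{\gamma_i\}_{i\in I}$. Define
\begin{align*}
d_I&=\max\{2\rho(Y):Y\in\fa^+,\ p(Y)\le1,\ \gamma_i(Y)=0\text{ for }i\in I\},\\
\kappa_I&=1-d_H^{-1}\max\{(\rho+\psi_I)(Y):Y\in\fa^+,\ p(Y)\le1\},\\
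d(\kappa)&=\min\{d_I: I\subseteq\Delta,\ \kappa_{I^\circ}\ge\kappa\}.
\end{align*}
Note that $\kappa_\emptyset=\frac12$ and $\kappa_\Delta=0$. Our main result is the following.

\begin{thm}\label{t:main}
Assume \eqref{e:met}. For every $\epsilon>0$, every Borel set $A$ of positive measure and every $T\ge1$,
\begin{equation}\label{e:main}
\mu\{x:xH_T\cap A=\emptyset\}\ll\big(T^{d(\kappa)-\epsilon}\mu(A)\big)^{-\kappa},
\end{equation}
with a constant depending only on $H$, the norm, $\kappa$, $C_0$ and $\epsilon$. Consequently $\alpha_{H,A}\ge d(\kappa)$ for every family of shrinking targets. Moreover, for $\eta<d(\kappa)$ and almost every $x$ we have $xH_T\cap A_{T^\eta}\ne\emptyset$ for all large $T$.
\end{thm}

This is best possible whenever the minimum defining $d(\kappa)$ is attained at a set $I$ with $\kappa_I>\kappa$:

\begin{thm}\label{t:sharp}
If $\kappa_I>0$, there is an ergodic action which satisfies \eqref{e:met} for every $\kappa<\kappa_I$ and for no $\kappa>\kappa_I$, and a stable family with $\alpha_{H,A}\le d_I$.
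\end{thm}

For $\SL_n(\R)$ with its usual norm, \eqref{e:GK} reads $\alpha_{H,A}\ge 2n(n-1)\kappa$. The true bound is a step function.

\begin{cor}\label{c:SL}
Let $H=\SL_n(\R)$, $n\ge3$, with a norm on $n\times n$ matrices, and let $0<\kappa\le\frac{n-2}{2n-2}$. Among stable targets in actions satisfying \eqref{e:met} for every exponent below $\kappa$, the least value of $\alpha_{H,A}$ is exactly $n\lceil2(n-1)\kappa\rceil$.
\end{cor}

\begin{rem}
The gain is larger for other norms. For the volume norm on $\SL_n(\R)$, $n\geq3$, the set $I=\{1,\dots,n-2\}$ has $\kappa_I\le\frac1{2n-2}$. For the corresponding action \eqref{e:GK} gives at most $\frac1{n-1}$, while Theorem \ref{t:univ} gives the correct value $1$.
\end{rem}

In rank one Theorem \ref{t:main} is empty. Here a different argument improves \eqref{e:GK} for every $\kappa<\frac12$.

\begin{thm}\label{t:one}
If $H$ has real rank one and \eqref{e:met} holds, then $\alpha_{H,A}\ge2\sqrt{\kappa(1-\kappa)}\,d_H$.
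\end{thm}

\begin{rem}
We do not claim that Theorem \ref{t:one} is sharp. Nor do we determine the optimal bound when the minimum defining $d(\kappa)$ is governed by rank one Levi factors, as it is for $\SL_n(\R)$ and $\frac{n-2}{2n-2}<\kappa<\frac12$. In that range \eqref{e:GK} can be better than Theorem \ref{t:main}.
\end{rem}

The proof of Theorem \ref{t:main} rests on the structure theorem of Nevo and Zimmer \cite{NZ}, as refined by Brieussel and Zheng \cite{BZ}. Fr\k{a}czyk and Gelander \cite{FG} applied that theorem to Ces\`aro averages of random walks to obtain geometric information. Gekhtman, Machado, Solan and Yifrach \cite{GMSY1,GMSY2} developed an effective theory of almost stationary measures, and they too use log-Lipschitz smoothing and square roots of densities. The new step here is the passage to optimal expansion. If a small set expands too slowly along a face of the Weyl chamber, then the endpoint of a walk started in the set fails to determine one component of the direction it came from. We show that this failure persists when the walk continues along the corresponding wall. After at most $r$ such steps we contradict the structure theorem. The constants in \eqref{e:main} come from compactness and are not explicit. Theorem \ref{t:one} adapts a classical finite propagation speed argument; compare \cite{Br,CGY}.

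\subsection{Logarithm laws}
Let $X=\Gamma\bk G$ with $\Gamma$ a lattice in a Lie group $G$, and give $X$ the distance induced by a left invariant Riemannian metric. Fix $o\in X$ and write $B_s(y)$ for metric balls. For tempered triples $(G,H,\Gamma)$, logarithm laws were proved in \cite{GK}. With the volume norm they hold in general.

\begin{cor}\label{c:log}
Let $H\le G$ be simple of real rank at least two, equipped with the volume norm and acting ergodically on $X$. If $\mu(X\setminus B_s(o))\asymp e^{-s}$ as $s\to\infty$, then for almost every $x$
\[
\lim_{T\to\infty}\frac{\sup_{h\in H_T}\dist(xh,o)}{\log T}=1.
\]
If $y\in X$ satisfies $\mu(B_s(y)U)\asymp s^{d_0}$ as $s\to0$, with $d_0>0$, then for almost every $x$
\[
\lim_{T\to\infty}\frac{-\log\inf_{h\in H_T}\dist(xh,y)}{\log T}=\frac1{d_0}.
\]
\end{cor}

\subsection{Optimal lifting}
Sarnak's lifting problem asks for the size of the smallest representative of a typical coset of a finite index subgroup of a lattice. Golubev and Kamber \cite{GoK} measure size by $\ell$ and derive the optimal answer from the density hypothesis. Unconditional results in higher rank are known for particular congruence families, for instance in $\SL_n(\Z)$ \cite{KL,AB,ABN}. Since \eqref{e:main} is uniform in the action, we obtain the following for all lattices and all subgroups.

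\begin{cor}\label{c:lift}
Let $\Gamma$ be a lattice in a simple group $H$ of real rank at least two, and let $\epsilon>0$. There is $c>0$ such that for every subgroup $\Gamma'\le\Gamma$ of finite index $V$, all but $O_{\Gamma,\epsilon}(V^{1-c})$ of the cosets in $\Gamma'\bk\Gamma$ contain an element $g$ with $\ell(g)\le(1+\epsilon)\log V$.
\end{cor}

\begin{rem}
The constant $1$ is optimal, since $\Gamma$ has at most $e^{(1+o(1))t}$ elements with $\ell\le t$. The Optimal Lifting Property conjectured in \cite{GoK} asks in addition that the direction of $a(g)$ can be prescribed. We do not prove that stronger statement.
\end{rem}

\section{Proofs}

\subsection{Preliminaries}
Fix a Weyl invariant Euclidean norm on $\fa$, and put $|h|=|a(h)|$. This length is symmetric and subadditive. From now on $U=\{h:|h|\le1\}$. Put $B_t=\{h:p(a(h))\le t\}$. Then $B_sB_t\subseteq B_{s+t}$, and
\[
B_{\log T-C}\subseteq H_T^{-1}\subseteq B_{\log T+C}.
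\]
Constants $C,C_1,C_2,\dots$ depend only on $H$ and its norm. Sets such as $AB_t$ are analytic, hence measurable.

Call a random element of $H$ \emph{spherical} if its law is bi-$K$-invariant. It can then be written as $ke^Yk'$, where $k,k',Y$ are independent, $Y\in\fa^+$, and $k,k'$ are uniform in $K$. Since $(H,K)$ is a Gelfand pair, the law of a product of independent spherical elements does not depend on their order.

For each $i\in\Delta$ fix an irreducible real representation $V_i$, acting on row vectors, whose highest weight $\chi_i$ is a positive multiple of the $i$th fundamental weight and has multiplicity one (see \cite[Chapter 6]{BQ}). Give $V_i$ a $K$-invariant inner product for which $\fa$ acts symmetrically. Then $\chi_i(a(h))$ is the logarithm of the operator norm of $h$. Let $v_i$ be a unit highest weight vector and put $\lambda_i(v)=\langle v,v_i\rangle$. The orbit $\cF^i=[v_i]H=[v_i]K$ in projective space carries the metric $\dist([v],[v'])=\|v\wedge v'\|$, where $v,v'$ are unit vectors.

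Let $P_I$ be the parabolic subgroup stabilizing the lines $[v_i]$, $i\notin I$. The flag variety $\cF_I=P_I\bk H$ is contained in $\prod_{i\notin I}\cF^i$. We give it the maximum metric and the $K$-invariant probability measure $d\xi$. Put $\cF=\cF_\emptyset$, with base point $\xi_*$. We use the same letter for a flag and its images in $\cF_I$.

The Iwasawa cocycle $\sigma:\cF\times H\to\fa$ is defined by $\chi_i(\sigma(\xi,h))=\log\|vh\|$, where $v$ is a unit vector representing the image of $\xi$ in $\cF^i$. Let $2\rho_I$ be the sum of the positive roots outside the span of $\{\gamma_i\}_{i\in I}$. It is a positive combination of the $\chi_i$, $i\notin I$. Hence
\[
c_I(\xi,h)=2\rho_I(\sigma(\xi,h))\le2\rho_I(a(h))
\]
is a cocycle on $\cF_I$. The Jacobian of $h$ at $\xi\in\cF_I$ is $e^{-c_I(\xi,h)}$, so
\begin{equation}\label{e:jac}
\E\,e^{-c_I(\xi,h)}=1\qquad\text{for all $\xi$ and all spherical }h.
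\end{equation}
The function $\Xi_I(h)=\int e^{-c_I(\xi,h)/2}d\xi=\Xi_I(h^{-1})$ is the spherical function of $L^2(\cF_I)$, with parameter $\psi_I$. The standard bounds for spherical functions \cite[\S4.6]{GV} give
\begin{equation}\label{e:sph}
e^{(\psi_I-\rho)(Y)}\ll\Xi_I(e^Y)\ll(1+|Y|)^{C}e^{(\psi_I-\rho)(Y)}\qquad(Y\in\fa^+).
\end{equation}
Integrating in Cartan coordinates, we get
\begin{equation}\label{e:Xi}
\frac1{m(H_T)}\int_{H_T}\Xi_I\,dm=m(H_T)^{-\kappa_I+o(1)}.
\end{equation}

\begin{lem}\label{l:add}
If $h,h_1,\dots,h_n$ are independent and spherical and $\xi\in\cF$, then
\[
\E\,|\sigma(\xi,h)-a(h)|\le C,\qquad \E\,\Big|a(h_1\cdots h_n)-\sum_j a(h_j)\Big|\le Cn.
\]
\end{lem}
\begin{proof}
Let $Y,Y'\in\fa^+$ and $k\in K$. Taking components along $v_i$, we see that both
\[
\chi_i(Y)-\log\|v_ike^Y\|\qquad\text{and}\qquad\chi_i\big(Y+Y'-a(e^Yke^{Y'})\big)
\]
lie between $0$ and $-\log|\lambda_i(v_ik)|$. The latter is integrable, because $k\mapsto\lambda_i(v_ik)$ is a nonzero analytic function on the compact connected group $K$. The $\chi_i$ form a basis of $\fa^*$, so this gives the first claim and the case $n=2$ of the second. The general case follows by induction.
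\end{proof}

The next lemma says that a spherical element near the wall $\gamma_i=0$, however large, is unlikely to bring two given points of $\cF^i$ together.

\begin{lem}\label{l:persist}
Given $\theta,\eta,Q>0$ there is $\theta'\in(0,\theta/2)$ with the following property. If $\zeta,\zeta'\in\cF^i$ satisfy $\dist(\zeta,\zeta')\ge\theta$, and $g$ is spherical with $\E\,\gamma_i(a(g))\le Q$, then
\[
\P\big(\dist(\zeta g,\zeta'g)<2\theta'\big)\le\eta.
\]
\end{lem}
\begin{proof}
Let $\fg=\mathfrak n^-\oplus\mathfrak m\oplus\fa\oplus\mathfrak n$ be the root decomposition of the Lie algebra of $H$. Write $\lambda=\lambda_i$, and let $v,v'$ be unit vectors representing $\zeta\neq\zeta'$. For $Z\in\fg$ put
\[
D_Z(h)=\lambda(vh)\lambda(v'hZ)-\lambda(v'h)\lambda(vhZ).
\]
If $Z$ lies in $\mathfrak m\oplus\fa\oplus\mathfrak n$, or in $\fg_{-\gamma_j}$ with $j\ne i$, then the functional $w\mapsto\lambda(wZ)$ is a multiple of $\lambda$, and so $D_Z=0$. Now let $Z\in\fg_{-\gamma_i}$. For $n\in\exp\mathfrak n$ we have $\operatorname{Ad}(n)Z-Z\in\mathfrak m\oplus\fa\oplus\mathfrak n$. Therefore
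\begin{equation}\label{e:D}
D_Z(ke^Yn)=e^{(2\chi_i-\gamma_i)(Y)}D_Z(k).
\end{equation}

Let $D(k)=\sum_ZD_Z(k)^2$, summed over a basis of $\fg_{-\gamma_i}$. We claim that $D$ is not identically zero on $K$. If it were, then by \eqref{e:D} and the Iwasawa decomposition $D_Z$ would vanish on $H$ for $Z\in\fg_{-\gamma_i}$ as well. On the nonempty open set where $\lambda(vh)\neq0$, the derivative of $\lambda(v'h)/\lambda(vh)$ along the left invariant field $Z$ is $D_Z(h)/\lambda(vh)^2$. This ratio would thus be killed by a generating set of $\fg$, and be locally constant. So for some constant $b$ we would have $\lambda((v'-bv)h)=0$ on an open set, and hence on $H$. Irreducibility gives $v'=bv$, a contradiction.

Since $D$ is analytic, its zero set is null. The set of pairs with $\dist(\zeta,\zeta')\ge\theta$ is compact, and $D$ depends continuously on the pair. So there is $\theta_1>0$ such that $\{k:D(k)<\theta_1^2\}$ has measure at most $\eta/2$ for all these pairs. For $g=ke^Yk'$, \eqref{e:D} gives
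\[
\dist(\zeta g,\zeta'g)\ge e^{-2\chi_i(Y)}\|(v\wedge v')ke^Y\|\gg e^{-\gamma_i(Y)}D(k)^{1/2}.
\]
Finally, $\gamma_i(Y)\le2Q/\eta$ with probability at least $1-\eta/2$.
\end{proof}

\subsection{Almost stationary measures}
In this subsection and the next we fix $\kappa$ and $C_0$, and consider all actions satisfying \eqref{e:met}. Put
\[
\cI=\{I\subseteq\Delta:\kappa_{I^\circ}\ge\kappa\},\qquad d=d(\kappa).
\]
We may assume $d>0$, so that $\Delta\notin\cI$. Let $\beta$ be the probability density on $H$ proportional to $e^{-R|h|}$, where $R$ is a fixed constant large enough for this to be integrable. Put $\beta_N=\frac1N\sum_{k=1}^N\beta^{*k}$.

We use two known facts about $\beta$-stationary measures. The first, due to Furstenberg \cite{Fu}, is that a stationary probability measure on $\cF_I\times\cF_I$ is carried by the diagonal. The second is the structure theorem, which we state for right actions. For an $H$-invariant measure it holds trivially with $I=\Delta$.

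\begin{thm}[{\cite{NZ}, \cite[Theorem 1.3]{BZ}}]\label{t:NZ}
Let $\nu$ be an ergodic $\beta$-stationary probability measure on a compact metrizable $H$-space $Z$. Then for some $I\subseteq\Delta$ there are a measurable $H$-equivariant map $(Z,\nu)\to\cF_I$ and a $P_{I^\circ}$-invariant probability measure $\nu^0$ on $Z$ with $\nu=\int_K\nu^0k\,dk$.
\end{thm}

We deduce that the endpoint of an almost stationary walk confined to a small set determines part of the direction it came from.

\begin{prop}\label{p:predict}
Given $\theta,\eta>0$ there are $N$ and $\delta>0$ such that the following holds in every action satisfying \eqref{e:met}. Let $x$ be a random point of $X$ with bounded density. Let $h$ be independent of $x$ with law $\beta_N*\tau$, where $\tau$ is any bi-$K$-invariant probability measure. Suppose that $\P(xh\notin D)\le\delta$ for some set $D$ with $\mu(D)\le\delta$. Then there are a Borel partition $X=\bigsqcup_{I\in\cI}X_I$ and Borel maps $\Phi_I:X\to\cF_I$ with
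\[
\sum_{I\in\cI}\P\big(xh\in X_I,\ \dist(\xi_*h,\Phi_I(xh))\ge\theta\big)\le\eta.
\]
\end{prop}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $N=n$ and $\delta=1/n$.

\emph{The limit.} By commutativity the law of $h$ has the form $\tau'*\beta$. So $xh$ has a density $F_n$ with $F_n(yg)\le e^{R|g|}F_n(y)$ for all $y$ and $g$. Applying Cauchy--Schwarz on $D$ and on its complement gives $\int\sqrt{F_n}\,d\mu\le2n^{-1/2}$.

Let $Z$ be the space of functions $z:H\to\R$ with $z(e)=0$ and $|z(gg')-z(g)|\le R|g'|$. It is compact and metrizable under pointwise convergence, and $H$ acts continuously by $(zg)(g')=z(gg')-z(g)$. On the invariant set $\{F_n>0\}$, the formula
\[
z_y(g)=\log F_n(yg)-\log F_n(y)
\]
defines an equivariant map $y\mapsto z_y\in Z$. Let $\tilde\nu_n$ be the law of $(z_{xh},\xi_*h)$ on $Z\times\cF$. Convolving the law of $h$ with $\beta$ changes it by at most $2/n$ in total variation. Hence, along a subsequence, $\tilde\nu_n$ converges weakly to a stationary measure $\tilde\nu$. Let $\nu$ be its projection to $Z$.

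For $\varphi\in C(Z)$ and $g\in H$ we have
\begin{equation}\label{e:conf}
\int\varphi(zg)\,d\nu=\int\varphi(z)e^{z(g^{-1})}\,d\nu,
\end{equation}
since the same identity holds for each $n$ by the invariance of $\mu$. Next apply \eqref{e:met} to $f_n(y)=\varphi(z_y)\sqrt{F_n(y)}$ and pair with $f_n$. Since $\int f_n\,d\mu\to0$, in the limit we obtain
\begin{equation}\label{e:limmet}
\frac1{m(H_T)}\int_{H_T}\int_Z\varphi(z)\varphi(zg)e^{z(g)/2}\,d\nu\,dm(g)\le C_0m(H_T)^{-\kappa}\int\varphi^2d\nu.
\end{equation}
By \eqref{e:conf}, the map $\varphi\mapsto\varphi(zg)e^{z(g)/2}$ is an isometry of $L^2(\nu)$. So \eqref{e:conf} and \eqref{e:limmet} extend to bounded Borel $\varphi$.

\emph{The ergodic components.} Let $\nu=\int\nu_\omega\,d\omega$ be the decomposition into ergodic stationary measures. Here $\omega$ is a Borel function of $z$ which is $H$-invariant modulo $\nu$. Multiplying $\varphi$ by functions of $\omega$ and using separability, we see that \eqref{e:conf} holds for almost every $\nu_\omega$. Taking $\varphi$ in \eqref{e:limmet} to be an indicator function depending only on $\omega$, we get for almost every $\omega$ and all large integers $T$
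\begin{equation}\label{e:comp}
\frac1{m(H_T)}\int_{H_T}\int_Ze^{z(g)/2}\,d\nu_\omega\,dm(g)\le C_0m(H_T)^{-\kappa}.
\end{equation}

Apply Theorem \ref{t:NZ} to such a component, obtaining $I$ and $\nu^0$, and put $J=I^\circ$. For $\xi=P_Jg$ the measure $\nu^\xi=\nu^0g$ is well defined. The measure $\bar\nu=\int\delta_\xi\otimes\nu^\xi\,d\xi$ on $\cF_J\times Z$ projects to $\nu_\omega$, and its translate by $g^{-1}$ is $e^{-c_J(\xi,g)}\bar\nu$. Comparing with \eqref{e:conf}, we find that $e^{z(g)}$ is the conditional expectation of $e^{-c_J(\xi,g)}$ given $z$. By the concavity of the square root,
\[
\int e^{z(g)/2}d\nu_\omega\ge\Xi_J(g).
\]
Now \eqref{e:comp} and \eqref{e:Xi} give $\kappa_J\ge\kappa$. Thus $I\in\cI$.

Disintegrate $\tilde\nu$ over $\omega$. Almost every $\tilde\nu_\omega$ is stationary and projects to $\nu_\omega$. Push it to $\cF_I\times\cF_I$, using the equivariant map of Theorem \ref{t:NZ} in the first coordinate. The image is stationary, so it lies on the diagonal. We conclude that for $\nu$-almost every $z$ there is $I\in\cI$ such that the conditional law of $\xi$ given $z$ projects to a point mass in $\cF_I$.

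\emph{Return to finite $n$.} By inner regularity we can therefore find finitely many disjoint compact sets $Z_l\subseteq Z$ of total $\nu$-measure greater than $1-\eta$, sets $I_l\in\cI$, and points $\zeta_l\in\cF_{I_l}$, such that $\dist(\xi,\zeta_l)<\theta$ for $\tilde\nu$-almost every $(z,\xi)$ with $z\in Z_l$. Enlarge the $Z_l$ to disjoint open sets $O_l$. The open set
\[
\bigcup_l O_l\times\{\xi:\dist(\xi,\zeta_l)<\theta\}
\]
has $\tilde\nu$-measure greater than $1-\eta$, and so the same is true of its $\tilde\nu_n$-measure for large $n$ in the subsequence. When $z_y\in O_l$, place $y$ in $X_{I_l}$ and set $\Phi_{I_l}(y)=\zeta_l$. Make any Borel choice elsewhere. This shows that the $n$th example was not a counterexample.
\end{proof}

\subsection{Expansion of small sets}
If $y$ is a random point of $X$ with bounded density $F$, let $S(y)=-\E\log F(y)$ be its entropy. Then $S(y)\ge-\log\|F\|_\infty$, and $S(y)\le\log\mu(D)$ if $y\in D$ almost surely. The next lemma consists of two forms of Gibbs' inequality.

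\begin{lem}\label{l:ent}
Let $y$ have bounded density.
\begin{enumerate}
\item If $h$ is bounded, spherical and independent of $y$, then for every Borel $\Phi:X\to\cF_I$,
\[
S(yh)-S(y)\ge-\E\,c_I(\Phi(yh),h^{-1}).
\]
\item Let $g$ be a random element, not necessarily independent of $y$, such that $yg$ has bounded density. If $u$ is uniform in $U$ and independent of $(y,g)$, then
\[
S(ygu)\ge S(y)-R\,\E|g|-C.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be the density of $y$, and let $F'$ be that of $yh$ or $ygu$ respectively. In the first case, the invariance of $\mu$ and \eqref{e:jac} give
\[
\E\Big[e^{-c_I(\Phi(yh),h^{-1})}\frac{F'(yh)}{F(y)}\Big]\le\int_XF'(y')\,\E\,e^{-c_I(\Phi(y'),h^{-1})}d\mu(y')=1.
\]
In the second case, integrating first over $u$ gives
\[
\E\Big[m(U)\beta(gu)\frac{F'(ygu)}{F(y)}\Big]\le\int_X\int_H\beta(h)F'(y'h)\,dm(h)\,d\mu(y')=1.
\]
Both claims now follow from Jensen's inequality for the logarithm.
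\end{proof}

The following proposition is the main step.

\begin{prop}\label{p:local}
For $0<\epsilon<d$ there are $\delta>0$ and $L\ge1$ such that the following holds in every action satisfying \eqref{e:met}. If $\mu(A)>0$ and $\mu(AB_L)<\delta$, then
\[
\mu(AB_t)\ge e^{(d-\epsilon)t}\mu(A)\qquad\text{for some }t\in[1,L].
\]
\end{prop}
\begin{proof}
For each $I\in\cI$ choose $Y_I\in\fa^+$ with $\gamma_i(Y_I)=0$ for $i\in I$, with $p(Y_I)=1$, and with $2\rho(Y_I)=d_I\ge d$. Once $I$ is fixed, $h_t$ and $h'_t$ denote spherical elements with Cartan projection $tY_I$, and $u$ is uniform in $U$.

There is a constant $C_1$ such that, for all $s,t\ge0$, all $\xi\in\cF_I$ and all $y$ of bounded density,
\begin{align}
\E\,c_I(\xi,h'_s)&\ge ds-C_1,\label{e:drift}\\
S(yuh_{t+s})&\ge S(yuh_th'_s)-C_1,\label{e:merge}
\end{align}
where the factors in each product are independent. The first bound follows from Lemma \ref{l:add}, since $\rho_I(Y_I)=\rho(Y_I)$. For the second, use commutativity to move $u$ to the right end on both sides. Realize $h_th'_s$ as $ke^Yk'$ and $h_{t+s}$ as $ke^{(t+s)Y_I}k'$. With $u'$ a further independent copy of $u$, we have $yh_{t+s}=(yh_th_s'u')g$, where
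\[
g=u'^{-1}k'^{-1}e^{(t+s)Y_I-Y}k'.
\]
Lemma \ref{l:add} bounds $\E|g|$ by a constant, and Lemma \ref{l:ent}(2) gives \eqref{e:merge}.

\emph{Choice of constants.} These are chosen in the following order, and none depends on the action or on $A$.
\begin{itemize}
\item Put $s=(2C_1+3)/\epsilon$.
\item Choose $\Lambda\geq1$ and $\theta>0$ so that, whenever $I\in\cI$ and $a(h)=sY_I$, the difference $|c_I(\xi,h^{-1})-c_I(\xi',h^{-1})|$ is always at most $\Lambda$, and is at most $1$ if $\dist(\xi,\xi')<\theta$.
\item Put $c=1/(2r\Lambda)$ and $\eta=c^{r+1}/2^{r+3}$.
\item By Lemma \ref{l:add}, choose $Q$ so that $\E\,\gamma_i(a(g))\le Q$ whenever $g$ is a product of at most $3r$ independent spherical elements, each of which lies in $U$ or satisfies $\gamma_i(a(\cdot))=0$. Take $\theta'$ from Lemma \ref{l:persist}.
\item Take $N$ and $\delta$ from Proposition \ref{p:predict}, applied with $\theta'$ and $\eta$.
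\item Let $w$ have law $\beta_N$. Choose $M_0\ge1$ with $\P(w\in B_{M_0})\ge\frac12$, and $C_2$ with $U\subseteq B_{C_2}$. For $1\le j\le r$ put
\[
N_j=\lceil d(M_{j-1}+C_2)+\log(2/c^r)\rceil,\qquad M_j=M_{j-1}+C_2+N_js.
\]
\item Choose $L\ge M_r$ with $\P(w\notin B_{L-M_r})\le\delta$.
\end{itemize}
Suppose that $\mu(AB_L)<\delta$ and yet
\begin{equation}\label{e:slow}
\mu(AB_t)<e^{(d-\epsilon)t}\mu(A)\qquad\text{for all }t\in[1,L].
\end{equation}

\emph{Construction of a walk.} Let $x$ be uniform in $A$ and independent of $w$. We construct further independent spherical elements $g_j\in B_{M_j-M_{j-1}}$, distinct indices $i_j\in\Delta$, and decreasing events $E_j$ with $\P(E_j)\ge c^j/2$. Write
\[
y_j=xwg_1\cdots g_j,\qquad\xi_j=\xi_*wg_1\cdots g_j,
\]
and start with $E_0=\{w\in B_{M_0}\}$.

Suppose that $j-1$ stages are complete. If $\{i_1,\dots,i_{j-1}\}$ is contained in no member of $\cI$, we stop. Otherwise choose $I\in\cI$ containing it. Since $\Delta\notin\cI$, we have $j\le r$. Work with the conditional probability $\P'=\P(\,\cdot\,|E_{j-1})$, and take $u,h_t,h_s'$ independent of everything so far. Under $\P'$ the point $y_{j-1}$ lies in $AB_{M_{j-1}}$ and has density at most $2/(c^r\mu(A))$. So by \eqref{e:slow} the function $\Psi(t)=S(y_{j-1}uh_t)$ satisfies
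\[
\Psi(N_js)-\Psi(0)\le(d-\epsilon)M_j+\log(2/c^r)\le N_j\big((d-\epsilon)s+1\big).
\]
Hence some $t\in\{0,s,\dots,(N_j-1)s\}$ has $\Psi(t+s)-\Psi(t)\le(d-\epsilon)s+1$. Fix this $t$ and put $g_j=uh_th'_s$. By \eqref{e:merge} and the choice of $s$,
\[
S(y_j)-S(y_{j-1}uh_t)\le ds-C_1-2.
\]
Let $\Phi:X\to\cF_I$ be any Borel map. Lemma \ref{l:ent}(1) now gives
\[
-\E'c_I(\Phi(y_j),h_s'^{-1})\le ds-C_1-2.
\]
On the other hand, the cocycle identity and \eqref{e:drift} give
\[
-\E'c_I(\xi_j,h_s'^{-1})=\E'c_I(\xi_{j-1}uh_t,h'_s)\ge ds-C_1.
\]
The two expectations differ by at least $2$. By the choice of $\theta$ and $\Lambda$,
\begin{equation}\label{e:nopredict}
\P'\big(\dist(\xi_j,\Phi(y_j))\ge\theta\big)\ge1/\Lambda.
\end{equation}

Let $m_y$ be the law of $\xi_j\in\cF_I$ given $y_j=y$, under $\P'$. For $i\notin I$, let $q_i(y)$ be the probability that two independent samples from $m_y$ have images in $\cF^i$ at distance at least $\theta$. Choose a Borel map $\Phi(y,b)$, $b\in[0,1]$, which has law $m_y$ when $b$ is uniform. Applying \eqref{e:nopredict} for each $b$ and integrating, we get $\sum_{i\notin I}\E'q_i(y_j)\ge1/\Lambda$. So some $i_j\notin I$ has $\E'q_{i_j}(y_j)\ge2c$. The event
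\[
E_j=E_{j-1}\cap\{q_{i_j}(y_j)\ge c\}
\]
then satisfies $\P'(E_j)\ge c$. This completes stage $j$.

\emph{The contradiction.} The construction stops after $n\le r$ stages. The element $wg_1\cdots g_n$ has law of the form $\beta_N*\tau$, and $\P(y_n\notin AB_L)\le\delta$. So Proposition \ref{p:predict} provides sets $X_I$ and maps $\Phi_I$. Choose $I\in\cI$ for which the event $E=E_n\cap\{y_n\in X_I\}$ has probability at least $c^r/2^{r+1}$. Then $c\,\P(E)\geq4\eta$. By the stopping rule there is $j$ with $i=i_j\notin I$.

Let $\zeta\in\cF^i$ be the image of $\xi_j$. On $E_{j-1}$, let $\zeta'\in\cF^i$ be the image of a new sample from the measure $m_{y_j}$ of stage $j$, independent of everything else given $y_j$. Within $E_{j-1}$, both $E$ and $y_n$ are determined by $y_j,g_{j+1},\dots,g_n$. Given these data, $\zeta$ and $\zeta'$ are independent and identically distributed. Since $q_i(y_j)\ge c$ on $E$,
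\[
\P\big(E,\ \dist(\zeta,\zeta')\ge\theta\big)\ge c\,\P(E)\ge4\eta.
\]
Put $g=g_{j+1}\cdots g_n$. At every stage after the $j$th, the chosen member of $\cI$ contains $i$. Hence $\E\,\gamma_i(a(g))\le Q$. Also $g$ is independent of $(E_{j-1},\zeta,\zeta')$. By Lemma \ref{l:persist}, or trivially if $j=n$,
\[
\P\big(E,\ \dist(\zeta g,\zeta'g)\ge2\theta'\big)\ge3\eta.
\]
On this event, one of $\zeta g$ and $\zeta'g$ is at distance at least $\theta'$ from the image of $\Phi_I(y_n)$ in $\cF^i$. By symmetry, this happens for $\zeta g$ on a subset of $E$ of probability at least $3\eta/2$. But $\zeta g$ is the image of $\xi_n$, so this contradicts the bound $\eta$ in Proposition \ref{p:predict}.
\end{proof}

\subsection{Shrinking targets}
We pass from measure estimates to exponents by the Borel--Cantelli argument of \cite{GK}. Note that $xH_T\cap A\neq\emptyset$ exactly when $x\in AH_T^{-1}$.

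\begin{lem}\label{l:BC}
Let $\{A_t\}$ be shrinking targets and let $b>0$.
\begin{enumerate}
\item Suppose that $\mu(A_tH_T^{-1})\ll_\epsilon T^{b+\epsilon}/t$ for all $\epsilon>0$. Then for $\eta>b$ and almost every $x$, we have $xH_T\cap A_{T^\eta}=\emptyset$ for all large $T$. In particular $\alpha_{H,A}\le b$.
\item Suppose that for each $0<\eta<b$ the measure of $X\setminus A_{T^\eta}H_T^{-1}$ decays like a negative power of $T$. Then for $\eta<b$ and almost every $x$, we have $xH_T\cap A_{T^\eta}\neq\emptyset$ for all large $T$. Moreover $\alpha_{H,A}\ge b$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the sets $A_{2^{k\eta}}H_{2^{k+1}}^{-1}$ have summable measures. For (2), so do the complements of $A_{2^{k\eta'}}H_{2^k}^{-1}$, where $\eta<\eta'<b$. Monotonicity gives the statements about all large $T$, and the bound in (1).

To finish (2), suppose that $x$ hits for all large $T$ but $\{h:xh\in A_{\|h\|^\eta}\}$ is bounded. Then $x$ lies in $E=\bigcap_tA_tH_{T_0}^{-1}$ for some integer $T_0$. By Poincar\'e recurrence, for almost every $x\in E$ there is an unbounded sequence $g_n$ with $xg_n\in E$. For each $n$ we can choose $h_n\in H_{T_0}$ with $xg_nh_n\in A_t$, with $t$ as large as we please. This contradicts boundedness.
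\end{proof}

For stable targets the hypothesis of (1) holds with $b=d_H$, because $H_T^{-1}$ is covered by $T^{d_H+o(1)}$ translates of $U$.

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $\epsilon<d$. Apply Proposition \ref{p:local} repeatedly, each time replacing the current set $A'$ by $A'B_t$, for as long as $\mu(A'B_L)<\delta$. Each step has $t\ge1$ and multiplies the measure by at least $e^{(d-\epsilon)t}$. So the process ends, and $D=AB_{t_0}$ has measure at least $\delta$ for
\[
t_0=(d-\epsilon)^{-1}\log(1/\mu(A))+L.
\]
The function $\pi_{T_1}1_D$ vanishes outside $DH_{T_1}^{-1}$. So for large $T_1$, \eqref{e:met} gives
\[
\mu(X\setminus DH_{T_1}^{-1})\le C_0^2\,\delta^{-1}m(H_{T_1})^{-2\kappa}\ll T_1^{-\kappa(d-\epsilon)}.
\]
Take $T_1=Te^{-t_0-2C}$. Then $DH_{T_1}^{-1}\subseteq AH_T^{-1}$ and $T_1^{d-\epsilon}\asymp T^{d-\epsilon}\mu(A)$. This proves \eqref{e:main}, which is trivial when $T_1$ is bounded. The remaining claims follow from Lemma \ref{l:BC}(2).
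\end{proof}

For the examples we use Poisson suspensions. Let $H$ act on a locally compact space $\Omega$, preserving a nonatomic Radon measure. Let $X$ be the space of locally finite subsets of $\Omega$, with the law of the Poisson process of that intensity. The orthogonal complement of the constants in $L^2(X)$ is $\bigoplus_{n\ge1}\operatorname{Sym}^nL^2(\Omega)$. Given decreasing sets $D_t\subseteq\Omega$ of measure $\asymp1/t$, let $A_t$ consist of the configurations that meet $D_t$. Then $\mu(A_t)\asymp1/t$, and $\mu(A_tH_T^{-1})$ is at most the measure of $D_tH_T^{-1}$.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Take $\Omega=\cF_I\times\R$, with the action $(\xi,s)h=(\xi h,s+c_I(\xi,h))$ and the invariant measure $e^s\,d\xi\,ds$. Put $D_t=\{e^s\le1/t\}$.

For $Y\in\fa^+$, let $\bar Y$ be its average under the reflection group generated by $\{\gamma_i\}_{i\in I}$. It lies in $\fa^+$ and is killed by these roots. By the convexity of $p$,
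\[
2\rho_I(Y)=2\rho(\bar Y)\le d_Ip(\bar Y)\le d_Ip(Y).
\]
Thus $c_I(\xi,h)\le d_Ip(a(h))$, and $D_tH_T^{-1}$ has measure $O(T^{d_I}/t)$. So the targets are stable, and $\alpha_{H,A}\le d_I$ by Lemma \ref{l:BC}(1).

The representation $L^2(\Omega)$ and all its tensor powers are induced from unitary representations of $P_I$. By Herz's majorization principle, a positive measure acts on them with norm at most its norm on $L^2(\cF_I)$. For a bi-$K$-invariant measure the latter norm is the integral of $\Xi_I$. Comparing $H_T$ with $B_{\log T+C}^{-1}$ and using \eqref{e:Xi}, we get \eqref{e:met} for all $\kappa<\kappa_I$, and in particular ergodicity. No larger exponent is possible, since the Fourier transform in $s$ shows that $L^2(\Omega)$ weakly contains $L^2(\cF_I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:univ}]
By property (T) in its quantitative form, \eqref{e:met} holds for all ergodic actions with the same $\kappa>0$ and $C_0$; see \cite{GN}. Since $\Delta^\circ=\Delta$ and $\kappa_\Delta=0$, every $I$ with $\kappa_{I^\circ}\geq\kappa$ is a proper subset. Hence $d(\kappa)\ge d_{\min}$, and Theorem \ref{t:main} gives the lower bound.

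By convexity, the minimum of $2\rho/p$ is attained on an edge of $\fa^+$. So $d_{\min}=d_I$ for some $I$ of size $r-1$. By the Howe--Moore theorem $\Xi_I$ vanishes at infinity. Then \eqref{e:sph} shows that $\psi_I<\rho$ on $\fa^+\setminus0$, so that $\kappa_I>0$. Now apply Theorem \ref{t:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:char}]
In higher rank this follows from Theorem \ref{t:univ}, because $d_{\min}=d_H$ exactly when $p$ is proportional to $\rho$.

Let $H$ have rank one, and take a torsion free cocompact lattice in its adjoint group. This is a nonelementary hyperbolic group, so it has a nontrivial normal subgroup of infinite index \cite{Ol}. Let $\Gamma_1\le H$ be the preimage of this subgroup. By \cite{Sa}, a normal covering of a closed negatively curved manifold, other than the universal one, has strictly smaller exponential growth rate than the universal covering. So the image of $UH_T^{-1}$ in $\Gamma_1\bk H$ has measure $O(T^b)$ for some $b<d_H$.

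Take $\Omega=(\Gamma_1\bk H)\times[0,1]$, with the trivial action on the second factor, and $D_t=\Gamma_1U\times[0,1/t]$. There are no invariant vectors in $L^2(\Omega)$, so the suspension is mixing by the Howe--Moore theorem. The targets are stable, and $\alpha_{H,A}\le b$ by Lemma \ref{l:BC}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:SL}]
Here $p(Y)=-Y_n$ for $Y=(Y_1\ge\dots\ge Y_n)$. If $I$ corresponds to blocks of sizes $(n_1,\dots,n_k)$, evaluation on the edges of $\fa^+$ gives
\[
d_I=n(n-n_1),\qquad\kappa_I=\frac{n-\max_jn_j}{2(n-1)}.
\]
Put $l=\lceil2(n-1)\kappa\rceil\le n-2$, and let $\kappa'<\kappa$ be close enough to $\kappa$ to give the same value of $l$. Suppose that $\kappa_{I^\circ}\ge\kappa'$. Either $n_1\le2$, or the first block survives in $I^\circ$ and so $n-n_1\ge l$. In both cases $d_I\ge nl$, and Theorem \ref{t:main} gives the lower bound. For equality, apply Theorem \ref{t:sharp} to the blocks $(n-l,1,\dots,1)$.
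\end{proof}

\subsection{Rank one}
\begin{proof}[Proof of Theorem \ref{t:one}]
Here $\ell=d_H\,p\circ a$. Parametrize the spherical functions $\phi_s=\phi_{-s}$ so that $\phi_{1/2}=1$ and the tempered axis is $i\R$. The spectrum of the $K$-invariant functions of mean zero lies in $i\R\cup[0,\frac12]$. On $[0,\frac12]$ the function $\phi_s(h)$ increases with $s$, and $\phi_s(h)\gg e^{(s-1/2)\ell(h)}$. Test \eqref{e:met} on vectors with spectrum in $[s_1,\frac12]$ and let $T\to\infty$. This shows that the spectrum lies in $i\R\cup[0,s_0]$, where $s_0=\frac12-\kappa$.

Fix a smooth bi-$K$-invariant probability density supported in $\{\ell\le1\}$, with spherical transform $G_0$. For $t>0$ put
\[
G(s)=G_0(s)\cosh\Big(t\sqrt{s^2-s_0^2}\Big).
\]
This function is even and entire, and is $O_{N,t}\big((1+|s|)^{-N}e^{(t+1)|\operatorname{Re}s|}\big)$ for every $N$. By the spherical Paley--Wiener theorem \cite[\S6.6]{GV}, it is the transform of a smooth bi-$K$-invariant function $f$ supported in $\{\ell\le t+1\}$. On the spectrum $|G|\le1$, while $G(\frac12)=\cosh(t\sqrt{\kappa(1-\kappa)})$.

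Let $A'=AK$ and $D=X\setminus A\{\ell\le t+1\}$. The function $x\mapsto\int1_{A'}(xh)f(h)\,dm(h)$ vanishes on $D$. Pairing it with $1_D$ and separating the constant term, we get
\[
G(\tfrac12)\,\mu(A')\mu(D)\le\sqrt{\mu(A')\mu(D)}.
\]
Hence $\mu(D)\le4e^{-2t\sqrt{\kappa(1-\kappa)}}/\mu(A)$. Take $t=d_H\log T-O(1)$ and apply Lemma \ref{l:BC}(2).
\end{proof}

\subsection{Logarithm laws and lifting}
For the volume norm in higher rank, the proof of Theorem \ref{t:univ} shows that \eqref{e:main} holds with $d(\kappa)=1$, uniformly over all ergodic actions.

\begin{proof}[Proof of Corollary \ref{c:log}]
The families $A_t=X\setminus B_{\log t}(o)$ and $A_t=B_{t^{-1/d_0}}(y)U$ are stable. So both parts of Lemma \ref{l:BC} apply with $b=1$. Thus for almost every $x$ and all large $T$, the set $xH_T$ meets $A_{T^\eta}$ if $\eta<1$ and misses it if $\eta>1$. Since $H_TU\subseteq H_{CT}$, both limits follow.
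\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lift}]
Choose an open neighborhood $O\subseteq U$ of the identity whose translates $gO$, $g\in\Gamma$, are disjoint. In $X=\Gamma'\bk H$ the $V$ sets $\Gamma'gO$ are disjoint, and each has measure $\asymp_\Gamma1/V$. Apply \eqref{e:main} to $A=\Gamma'O$ with $T=V^{1+\epsilon/2}$ and a sufficiently small loss in the exponent. The complement of $AH_T^{-1}$ then has measure $O(V^{-c})$, so it contains only $O(V^{1-c})$ of these sets. For each of the others, the coset $\Gamma'g$ meets $OH_T^{-1}O^{-1}$. It therefore contains an element with $\ell\le(1+\epsilon/2)\log V+O(1)$. This proves the claim for large $V$, and bounded $V$ is absorbed in the implied constant.
\end{proof}

\end{document}
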